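\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathbf{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inn}{int}

\begin{document}

\title[The critical dimension for stable solutions as $p\to1$]{The critical dimension for stable solutions to $p$-Laplace equations stays bounded as $p\to1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stable solutions to $-\Delta_pu=f(u)$ have been conjectured to be bounded, for every nonlinearity, when $n<p+4p/(p-1)$. This threshold tends to infinity as $p\to1$. We prove that the true critical dimension is instead bounded on the whole interval $1<p\le2$. For every large $n$ we construct a smooth bounded domain of $\R^n$ in which, for all $p$ close enough to $1$, the Dirichlet problem has a stable energy solution with a power singularity, for a suitable smooth positive $f$. This solution is the increasing limit of regular stable solutions. The nonlinearity is not monotone.
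\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a smooth bounded domain, $p>1$, and $f\in C^1(\R)$. We study the equation
\begin{equation}\label{eq}
-\Delta_pu=-\dv(|\nabla u|^{p-2}\nabla u)=f(u)\qquad\text{in }\Omega
\end{equation}
and its Dirichlet problem
\begin{equation}\label{dir}
-\Delta_pu=f(u)\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
With $F'=f$, the corresponding energy is
\[
\E(u):=\int\Big(\frac1p|\nabla u|^p-F(u)\Big)dx .
\]
An \emph{energy solution} to \eqref{dir} is a distributional solution $u\in W^{1,p}_0(\Omega)$ with $f(u)\in L^1(\Omega)$. It is \emph{regular} if $f(u)\in L^\infty(\Omega)$, and then $u\in C^1(\overline\Omega)$ by \cite{DiB,L,T}. For $1<p\le2$, a regular solution is \emph{stable} if
\begin{equation}\label{stab}
\int_{\{\nabla u\ne0\}}\Big(|\nabla u|^{p-2}|\nabla\varphi|^2+(p-2)|\nabla u|^{p-4}(\nabla u\cdot\nabla\varphi)^2\Big)dx\ge\int_\Omega f'(u)\varphi^2\,dx
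\end{equation}
for all $\varphi\in W^{1,2}_0(\Omega)$ with $\int|\nabla u|^{p-2}|\nabla\varphi|^2<\infty$. For a solution with an isolated singularity, \eqref{stab} is required for those $\varphi$ which vanish near the singular point, as in \cite{CCaSa}.

The basic question is in which dimensions stability implies boundedness. Let $N(p)$ be the smallest $n$ for which there is no constant $C=C(n,p)$ such that
\begin{equation}\label{apriori}
\|u\|_{L^\infty(B_{1/2})}\le C\|u\|_{W^{1,p}(B_1)}
\end{equation}
for all regular stable solutions to \eqref{eq} in $B_1\subset\R^n$ with $f>0$. Boundedness has been conjectured to hold whenever
\begin{equation}\label{conj}
n<p+\frac{4p}{p-1};
\end{equation}
see \cite{M}, \cite{CMS}, and \cite[\S3.5.2]{C}. This would give $N(p)\to\infty$ as $p\to1$. The aim of this paper is to show that $N(p)$ is bounded on $(1,2]$, and that the conjecture fails also for the Dirichlet problem.

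\subsection{Available results}
For $p=2$, Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} proved the interior estimate for $n\le9$ and $f\ge0$. The sign condition is removed in the recent preprint \cite{HZZ}.

For general $p$, condition \eqref{conj} comes from the case $f(u)=\lambda e^u$, where it is sharp \cite{GPP,JS}: if it fails, the minimal solutions in a ball increase to an unbounded stable solution. Cabr\'e, Capella, and Sanch\'on \cite{CCaSa} showed that \eqref{conj} gives boundedness of radial stable solutions for every $f$. For $p<2$ and positive, increasing, convex $f$, Sanch\'on \cite{San} bounded the extremal solution when $n<p+\frac{2p}{p-1}(1+\sqrt{2-p})$. This range has the same growth as \eqref{conj} when $p\to1$.

Without symmetry, Castorina and Sanch\'on \cite{CasSa} reached $n\le p+2$ by geometric methods, and Miraglio \cite{M} obtained an interior estimate for every $f\in C^1$ in a larger range. Cabr\'e, Miraglio, and Sanch\'on \cite{CMS} then proved the conjectured interior estimate for $p\ge2$ and $f\ge0$. For $1<p<2$ they obtained $N(p)\ge5p$, a bound which was not expected to be sharp. Luo \cite{Luo} extends these results to variable coefficients.

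\subsection{New results and strategy of the proof}

\begin{theorem}\label{main}
There exist $n_0\in\mathbb N$ and $\beta>0$ with the following property. For every $n\ge n_0$ there is a smooth bounded domain $\Omega\subset\R^n$, containing the origin, such that \textup{(i)} and \textup{(ii)} hold whenever $1<p\le1+e^{-n^2}$.
\begin{itemize}
\item[(i)] For some positive $f\in C^\infty(\R)$, problem \eqref{dir} has a stable energy solution $u\in C^1(\overline\Omega\setminus\{0\})$ such that $u(x)\ge c|x|^{-\beta}$ near the origin, with $c>0$.
\item[(ii)] There are bounded positive $f_K\in C^\infty(\R)$ with $f_K\uparrow f$, and regular stable solutions $u_K$ to \eqref{dir} with nonlinearity $f_K$, which are bounded in $W^{1,p}_0(\Omega)$ and increase to $u$.
\end{itemize}
As a consequence,
\begin{equation}\label{bounded}
\sup_{1<p\le2}N(p)<\infty .
\end{equation}
\end{theorem}

\begin{remark}
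By \eqref{bounded}, the bound $5p$ of \cite{CMS} has the right order of magnitude as $p\to1$, while \eqref{conj} does not. Our $f$ is not monotone, and by \cite{San} the same phenomenon cannot occur for extremal solutions with convex $f$. We do not decide whether \eqref{conj} is the exact range for extremal solutions. The number $n_0$ comes from compactness arguments and is not explicit.
\end{remark}

The solution is obtained from an obstacle problem in which the obstacle is never touched.

\begin{proposition}\label{key}
There exist $n_0$ and $\beta>0$, and for each $n\ge n_0$ a smooth bounded domain $\Omega\ni0$, such that the following holds for $1<p\le1+e^{-n^2}$. There are $F\in C^\infty(\R)$, with $F(0)=0$ and $f=F'\ge p-1$, and a function $\bar u>0$, locally bounded in $\R^n\setminus\{0\}$ and tending to $+\infty$ at $0$, such that $F(\bar u)$ and $\sup_{[0,\bar u]}f$ belong to $L^1(\Omega)$, and the smallest minimizer $u$ of $\E$ in $\{v\in W^{1,p}_0(\Omega):0\le v\le\bar u\}$ satisfies:
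\begin{itemize}
\item[(a)] $\bar u-u$ has a positive lower bound on each compact subset of $\overline\Omega\setminus\{0\}$;
\item[(b)] $|\{u\ge cr^{-\beta}\}\cap B_r|\ge cr^n$ for some $c>0$ and all small $r$.
\end{itemize}
\end{proposition}

We describe the mechanism informally. When $p$ is close to $1$ and $F$ is a staircase, $u$ is close to a step function. Its jumps are nested soap films, each with a tension and a pressure, which may touch but cannot cross. A single closed film is unstable. In our configuration, however, each film is held in place by the previous one.

The films born at larger scales stick together and form a heavy \emph{wall}, the boundary of a union of two overlapping cones. Each new film follows this wall and is closed by a \emph{cap}. The cap is high in one cone and passes through the overlap into the other, where it forms a pocket. The next film is trapped in that pocket and forms a new pocket in the first cone, and so on. Each film adds its tension to the wall, and this makes $u$ unbounded.

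In large dimension the mean curvature of these symmetric films is, to leading order, a first order operator, and the cycle can be computed. The configuration is very sensitive to the parameters. We therefore choose $F$ scale by scale, through a feedback law based on measurements of approximate minimizers. This is done in Section~\ref{s:con}. The first order limit is derived in Section~\ref{s:lim} and analyzed in Section~\ref{s:proof}.

Several standard ideas are used. We produce local minimizers through an inactive constraint, in the spirit of \cite{KS}. Lemma~\ref{lattice} is a variant of polarization \cite{BS}. The first order limit is of the type studied in \cite{ES}, and the weight of the large dimension acts as in elliptic regularization \cite{I}. We also need the viability theorem; see \cite[Chapter 4, \S2]{CLSW}. A \emph{normal} to a closed set $Z$ at $X\in Z$ is a vector $\nabla\phi(X)\neq0$, where $\phi$ is smooth and $\phi|_Z$ has a local maximum at $X$.

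\begin{theorem}[Viability]\label{viab}
Let $Z$ be relatively closed in an open set $\mathcal U\subset\R^d$. Let $\mathcal F$ be an upper semicontinuous map on $\mathcal U$ with nonempty compact convex values. Assume that $\min_{V\in\mathcal F(X)}V\cdot\nu\le0$ for every normal $\nu$ to $Z$ at every $X\in Z$. Then from each point of $Z$ starts a solution of $\dot X\in\mathcal F(X)$ that stays in $Z$, and is defined for all positive times or until it leaves every compact subset of $\mathcal U$.
\end{theorem}

In particular, $Z$ is invariant under any Lipschitz vector field satisfying this condition. We also recall that normals to a local Hausdorff limit of closed sets are limits of normals.

\section{Construction of the obstacle problem}\label{s:con}

We use small constants $\lambda_*,\eta_0,\eta,\alpha,1/n$. They are chosen in this order, each one small depending on the previous ones. Throughout, $1<p\le1+e^{-n^2}$. Inequalities between vectors are understood componentwise.

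\subsection{Monotone minimizers}
Let $m=(m_1,m_2):=(1,2)$. Write $x=(x_0,x_1,x_2)\in\R^{d_0}\times\R^{d_1}\times\R^{d_2}=\R^n$, where $d_i=m_i^2\lfloor\alpha n\rfloor$ for $i=1,2$, and set
\[
s_i:=|x_i|,\qquad r:=|x|,\qquad \xi:=\log r,\qquad y:=\frac{(s_1,s_2)}{\sqrt\alpha\,r}.
\]
We call a function \emph{monotone} if it depends only on $(r,s_1,s_2)$, is nonincreasing in $r$, and is nondecreasing in $s_1$ and $s_2$. A set is monotone if its indicator function is.

\begin{lemma}\label{lattice}
Let $\psi\ge0$ have bounded support, and let $F\in C^1$ be nondecreasing, with $F(0)=0$ and $F(\psi)\in L^1$. Then $\E$ has a smallest minimizer $u$ in $\{v\in W^{1,p}(\R^n):0\le v\le\psi\}$. It increases when $\psi$ and $F'$ increase. If $\psi$ is monotone, so is $u$.
\end{lemma}

\begin{proof}
If $\widetilde\E$ is the energy of $\widetilde F=F+R$, with $R$ nondecreasing, then
\begin{equation}\label{submod}
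\E(u\wedge v)+\widetilde\E(u\vee v)=\E(u)+\widetilde\E(v)-\int\big(R(u)-R(v)\big)_+dx .
\end{equation}
Hence minimizers form a lattice, which is compact in $L^1$, and the one with least integral is the smallest. The comparison statement also follows from \eqref{submod}.

Let $\psi$ be monotone. By uniqueness, $u$ depends only on $(s_0,s_1,s_2)$. Let $X$ be a coordinate of $x_0$ and $Y$ a coordinate of $x_1$ or $x_2$. Let $\mathcal R_\theta$ be the rotation by a small angle $\theta>0$ in the $(X,Y)$ plane, and put $u_\pm=u\circ\mathcal R_{\pm\theta}$ and $\psi_\pm=\psi\circ\mathcal R_{\pm\theta}$. Then $XY(\psi_+-\psi_-)\ge0$, and $u_+-u_-$ is odd in $X$ and in $Y$. Define $v_+=u_+\vee u_-$ in $\{XY>0\}$, $v_+=u_+\wedge u_-$ elsewhere, and $v_-=u_++u_--v_+$. These functions lie in $W^{1,p}$, satisfy $0\le v_\pm\le\psi_\pm$, and have total energy $2\E(u)$. Thus they are minimizers for $\psi_\pm$, so $v_\pm\ge u_\pm$, and therefore $v_\pm=u_\pm$. Letting $\theta\to0$ gives the monotonicity in $s_1$ and $s_2$. The same argument, with translations in $X$ and the half-spaces $\{\pm X>0\}$, gives the monotonicity in $r$.
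\end{proof}

\subsection{Profiles and feedback}
For $y\in(0,\infty)^2$ define $b=(b_1,b_2)$, $\Gamma$, and $U$ by
\[
b_i(y_i):=y_i-\frac{m_i^2}{y_i},\qquad \Gamma(y):=\sum_i\int_{m_i}^{y_i}b_i,\qquad U:=\frac{|b|^2}2-\Gamma .
\]
Note that $U(m)=0$ and $\partial_iU=m_i^2b_i/y_i^2$. Let $a>m$ be given by $b_i(a_i)=\lambda_*$, and set
\[
D:=\{y_1>a_1\}\cup\{y_2>a_2\},\quad D':=\{y_1>a_1-\eta_0\}\cup\{y_2>a_2-\eta_0\},\quad Q:=\{y\ge a\}.
\]
The wall will be close to $\{y\in\partial D\}$. On $\overline D$ consider
\[
\sigma_k(y):=(-1)^k\big((a_1-y_1)_+-(a_2-y_2)_+\big).
\]
It is an arclength parameter on $\partial D$, it vanishes exactly on $Q$, and $|\dot\sigma_k|\le|\dot y|$ along curves in $\overline D$. Let $V_k(\sigma)$ be the value of $U$ at the point of $\partial D$ where $\sigma_k=\sigma$. Then $U\ge V_k\circ\sigma_k$ in $\overline D$, with equality only on $\partial D$. Let $\ell_k$ be the minimum point of $V_k$ in $\{\sigma>0\}$. The next lemma is proved in Appendix~\ref{app}.

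\begin{lemma}\label{profile}
For $\lambda_*$ small there exist $\ell\in(0,\ell_k)$, numbers $\Delta_k>0$, and nonincreasing Lipschitz functions $G_k$, the last two depending only on the parity of $k$, such that:
\begin{itemize}
\item[(a)] $G_k=V_k(-\ell)$ for $\sigma\le-\ell$, $G_k$ is constant for $\sigma\ge\ell_k$, $\Delta_k=(V_k-G_k)(\ell)$, and
\[
\tfrac12(G_k')^2=V_k-G_k>0\ \text{ on }(-\ell,\ell],\qquad \tfrac12(G_k')^2=V_k-G_k-\tfrac23\Delta_k>0\ \text{ on }(\ell,\ell_k];
\]
\item[(b)] $V_k'>0$ on $[-\ell,0)$, and $G_k'(\ell^-)>V_k'(\ell)$;
\item[(c)] $\max G_k-\min G_k<\Delta_0+\Delta_1$;
\item[(d)] $\Gamma+G_k\circ\sigma_k$ is nondecreasing in each variable on $\overline D\cap\{y\ge m\}$;
\item[(e)] as $\lambda_*\to0$, we have $G_k=O(\lambda_*^2)$, $G_k'=O(\lambda_*)$, and $\Delta_0/\Delta_1\to1$.
\end{itemize}
\end{lemma}

For $|\gamma|\le2\eta$, let $G_k^\gamma$ solve $G'=-\sqrt{2(V_k-G)}$ with $G(0)=G_k(0)+\gamma$, on a fixed interval slightly larger than $[0,\ell]$.

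The function in (d) has the form $\Psi_{k,1}(y_1)+\Psi_{k,2}(y_2)$, with $\Psi_{k,i}$ nondecreasing on $[m_i,\infty)$. For $y\ge0$ put
\[
\Psi_k(y):=\sum_i\Big(\Psi_{k,i}(y_i\vee m_i)-\tfrac14(y_i-3)_+^2\Big).
\]
This function is nondecreasing in each variable. On $\overline D$ we have $\Psi_k-\Gamma\le G_k\circ\sigma_k$, with equality if $m\le y\le(3,3)$. Moreover, $\Psi_k-\Gamma\to-\infty$ when some $y_i$ tends to $0$ or $\infty$.

The position $z\in\R^2$ of the wall will obey the control system
\begin{equation}\label{ode}
\dot z_i=b_i(z_i)-\lambda\quad(i=1,2),\qquad\dot\lambda=\omega-\lambda,
\end{equation}
with time $-\xi$. For $\omega=\lambda_*$ it has the equilibrium $(a,\lambda_*)$. Since $b_1'(a_1)\ne b_2'(a_2)$, its linearization is controllable. Hence there is an affine feedback $\omega(z,\lambda)$, with $\omega(a,\lambda_*)=\lambda_*$, that makes the equilibrium asymptotically stable \cite[Chapter 5]{So}. We truncate it so that $|\omega-\lambda_*|\le\lambda_*/10$.

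\subsection{The domain, the obstacle, and the nonlinearity}
Let $e^{\xi_*}:=\sqrt\alpha\lambda_*/10$ and
\[
\Omega_0:=\{y\in D,\ \xi<\alpha\Psi_1(y)\}\cup\{\xi<\xi_*\}.
\]
This set is open, bounded, star-shaped, and monotone. Let $\Omega$ be a smooth monotone domain that agrees with $\Omega_0$ outside the $\alpha^3$-neighborhood of $\partial\Omega_0$. To obtain it, extend $1_{\Omega_0}$ to a monotone function of $(r^2,s_1^2,s_2^2)\in\R^3$, mollify it, and take the component of the origin in a regular superlevel set.

We will choose numbers $\Lambda_k$, $T_k$, and $A_k$ for $k\ge1$, starting with $\Lambda_1=0$ and $T_1=1$. Put
\[
\xi_k:=\alpha\Lambda_k,\qquad h_k:=e^{-\xi_k},\qquad t_k:=T_1+\dots+T_k,\qquad t_0:=0,\qquad\delta:=\alpha^4 .
\]
The $k$-th film consists of the levels between $t_{k-1}$ and $t_k$. It has tension $T_k$ and, when free, mean curvature about $nh_k$. Define the monotone open sets
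\[
C_k:=\{\xi<\xi_k+\alpha(\Psi_k(y)+\eta)\},\qquad O_k:=\big(C_k\cap\{y\in D'\}\big)\cup\{\xi<\xi_k-1/\alpha\},
\]
and the obstacle
\[
\bar u(x):=t_{j-1}+\delta T_j,\qquad\text{where $j$ is the first index with }x\notin O_j .
\]
Fix a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,-2\delta]$ and to $1$ on $[0,\infty)$, convex on $(-\infty,-\delta]$, and with $\chi(-\delta)=1-\delta$. Set
\begin{equation}\label{F}
\chi_k(t):=\chi\Big(\frac{t-t_k}{T_k}\Big),\qquad F(t):=(p-1)t+\sum_kA_k\chi_k(t).
\end{equation}

We use the \emph{height} $w:=\xi/\alpha-\Gamma(y)$ and three nondecreasing functionals. The first measures the $k$-th cap over $Q$:
\[
I_{k,0}(v):=\int_{Q\cap[0,4]^2}\int_{-2\eta}^{2\eta}\chi_k(v)\,e^{c/\alpha}\,dc\,dy,\qquad\text{where } w=\Lambda_k+G_k(0)+c .
\]
The other two measure the wall. With $k':=\max\{1,k-\lceil1/\alpha\rceil\}$, let $I_{k,1}(v)$ be the average of $\chi_{k'}(v)$, with respect to $d\xi\,dy$, over
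\[
\alpha\le\xi-\xi_k\le2\alpha,\qquad|y_1-a_1|\le\eta_0,\qquad m_2\le y_2\le(m_2+a_2)/2 .
\]
Define $I_{k,2}$ by exchanging the indices $1$ and $2$.

\emph{Step $k$ of the construction.} Suppose that $\Lambda_j$ and $T_j$ are known for $j\le k$, together with compact intervals $J_j$ for $j<k$. Let
\[
J_k:=nT_kh_k(t_kh_k)^{p-1}\,[1,1+1/n].
\]
For $j\le k$, let $A_j(\theta)$ be the increasing affine parametrization of $J_j$ by $\theta\in[0,1]$. Let $u^\theta$ be the smallest minimizer for the potential $(p-1)t+\sum_{j\le k}A_j(\theta)\chi_j(t)$ and the obstacle $1_\Omega(\bar u\wedge t_k)$, which is already determined. It increases with $\theta$. So there is $\theta_k\in[0,1-1/n]$ such that
\begin{equation}\label{pigeon}
I_{k,i}(u^{\theta_k+1/n})-I_{k,i}(u^{\theta_k})\le C_\alpha/n\qquad\text{for } i=0,1,2 .
\end{equation}
Replace each $J_j$, $j\le k$, by $A_j([\theta_k,\theta_k+\frac1{2n}])$, and record
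\begin{gather*}
\gamma_k:=\alpha\log\big(e^{-2\eta/\alpha}+I_{k,0}(u^{\theta_k})\big),\qquad z_{k,i}:=a_i+\eta_0\big(1-2I_{k,i}(u^{\theta_k})\big),\\
\lambda_k:=\frac{1}{\sqrt\alpha\,t_kh_k}\sum_{j\le k}T_jh_j .
\end{gather*}
The obstacle gives $|\gamma_k|\le2\eta$. Let $\omega_k:=\frac9{10}\lambda_*$ if $\xi_k>\xi_*$, and $\omega_k:=\omega(z_k,\lambda_k)$ otherwise. Finally, set
\begin{equation}\label{rule}
\Lambda_{k+1}:=\Lambda_k+G_k^{\gamma_k}(\ell)-V_k(\ell),\qquad T_{k+1}:=\sqrt\alpha\,(\xi_k-\xi_{k+1})\,\omega_kt_k .
\end{equation}

This completes the step. Let $A_j$ be the common point of the successive intervals $J_j$. Let $u$ be the smallest minimizer for \eqref{F} and the obstacle $1_\Omega\bar u$. It is monotone.

From \eqref{rule} we have $\Lambda_k-\Lambda_{k+1}=\Delta_k+O(\eta)$ and $c\alpha^{3/2}\le T_{k+1}/T_k\le3/2$, as well as
\begin{gather}
\Lambda_{k+1}+\max G_{k+1}=\Lambda_k+G_k^{\gamma_k}(\ell),\label{top}\\
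\lambda_{k+1}=\frac{t_k}{t_{k+1}}\Big(e^{\xi_{k+1}-\xi_k}\lambda_k+(\xi_k-\xi_{k+1})\omega_k\Big).\label{lam}
\end{gather}
Also $h_k^\beta\le t_k\le h_k$, with $\beta:=\sqrt\alpha\lambda_*/2$. Since $|O_k|\le Ch_k^{-n}$, the integrability conditions in Proposition~\ref{key} hold. Solving \eqref{lam}, we find that, as $\alpha\to0$,
\begin{equation}\label{early}
\lambda_k=(1+o(1))\,\lambda_*\big(9+e^{\xi_k-\xi_*}\big)/10\qquad\text{while }\xi_k\ge\xi_* .
\end{equation}

The later steps do not spoil the measurements.

\begin{lemma}\label{obs}
For $n$ large, $0\le I_{k,i}(u)-I_{k,i}(u^{\theta_k})\le C_\alpha/n$ for all $k$ and $i$.
\end{lemma}

\begin{proof}
Lemma~\ref{lattice} gives $u\ge u^{\theta_k}$. Let $u^+:=u^{\theta_k+1/n}$, and let $A_j^+$ be its coefficients. We have $\E(u\wedge t_k)\le\E(u)+e_k$, where
\[
e_k:=\sum_{j>k}\big(A_j|O_j|+(p-1)T_j|O_{j-1}|\big).
\]
Apply \eqref{submod} to $u\wedge t_k$ and $u^+$. By the minimality of $u$ and of $u^+$,
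\begin{equation}\label{sandwich}
\sum_{j\le k}(A_j^+-A_j)\int\big(\chi_j(u)-\chi_j(u^+)\big)_+dx\le e_k .
\end{equation}
For $k'\le j\le k$, the construction gives $A_j^+-A_j\ge n^{-C/\alpha}A_j$.

Up to a constant factor, the density of $dx$ in the variables $(\xi,y)$ is
\[
e^{n\xi}(1-\alpha|y|^2)^{(d_0-2)/2}y_1^{d_1-1}y_2^{d_2-1}.
\]
After normalization, and for $n$ large, it equals $\exp\big(n\alpha(w+O(\alpha))\big)$ for $y$ in compact subsets of $(0,\infty)^2$. The inequality $\log(1-\alpha|y|^2)\le-\alpha|y|^2$ and the quadratic term in $\Psi_j$ give
\[
|O_j|\le\exp\big(n\alpha(\Lambda_j+\max G_j+\eta+O(\alpha))\big).
\]
By \eqref{top}, $\Lambda_{k+1}+\max G_{k+1}\le\Lambda_k+G_k(0)-5\eta$. On the other hand, $w\ge\Lambda_k+G_k(0)-2\eta$ on the three regions of integration. Since $p-1\le e^{-n^2}$, \eqref{sandwich} yields $I_{k,i}(u)\le I_{k,i}(u^+)+e^{-n\alpha\eta}$. We conclude by \eqref{pigeon}.
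\end{proof}

Let $i(k)$ be the last index with $\xi_{i(k)}\ge\xi_k+1+1/\alpha$, or $i(k)=1$ if there is none. With the convention $\xi_0=+\infty$, we say that $k$ is \emph{good} if:
\beg\begin{itemize}
\item[(G1)] $\gamma_k\ge-\eta$;
\item[(G2)] $|z_k-a|+|\lambda_k-\lambda_*|\le\eta$, provided $\xi_k\le\xi_*$;
\item[(G3)] $u\le t_{k-1}+\delta T_k/2$ in a neighborhood of $\R^n\setminus C_k$;
\item[(G4)] $u\le t_{i(k)-1}+\delta T_{i(k)}/2$ in a neighborhood of $\{\xi_k\le\xi\le\xi_{k-1},\ y\notin D'\}$.
\end{itemize}
We will prove that, for $\alpha$ small and then $n$ large, every $k$ is good.

\section{The limit of large dimension}\label{s:lim}

Arguing by contradiction, we assume until the end of Subsection~\ref{ss:caps} the following. For a sequence $\alpha\to0$, there are arbitrarily large $n$, and admissible $p$, for which some index is not good. Let $k$ be the first such index.

In this section $\alpha$ is fixed and $n\to\infty$. The function $u_n(x):=u(x/h_k)/t_k$ is a constrained minimizer for the potential $nF_n(t):=(t_kh_k)^{-p}F(t_kt)$. We rescale all the data accordingly and keep their names, so that $\xi_k=\Lambda_k=0$ and $t_k=1$. Indices are always compared through $j-k$.

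Along a subsequence, all the numbers attached to each index converge, and
\[
F_n\to\bar F:=\sum_jT_jh_j\chi_j\qquad\text{in }C^1_{\rm loc}([0,\infty)).
\]
If $k\to\infty$, the indices extend to $-\infty$ and the limit of $\Omega$ is the whole space.

We regard $u_n$ as a function of $X=(s_0,s_1,s_2)$. These functions are monotone and locally bounded off the origin. So we may assume that they converge a.e. in the open octant to a monotone function $v$. For $X\neq0$ in the closed octant, we claim that
\begin{equation}\label{unif}
v\le t\ \text{ near }X\quad\Longrightarrow\quad u_n\le t+o(1)\ \text{ uniformly near }X .
\end{equation}
If $s_0>0$ this follows from monotonicity, as does the analogous lower bound in the open octant.

If $s_0=0$, write $x'=(x_1,x_2)$ and let $(0,\bar x')$ represent $X$. By minimality, $-\Delta_pu_n\le Cn$ near $X$. In $\{|x_0|<\e,\ |x'-\bar x'|<\rho\}$, with $\e<\rho$, consider
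\[
\psi=t+\e+K(|x'-\bar x'|^2+\e^2-|x_0|^2),\qquad K\rho^2=1+\sup u_n .
\]
Since $d_0-d_1-d_2\ge3n/4$, we have $-\Delta_p\psi\ge Kn|\nabla\psi|^{p-2}\ge n/(4\rho)\ge Cn$ for $\rho$ small. Moreover, $\psi\ge u_n$ on the boundary for $n$ large. Hence $\psi\ge u_n$, and \eqref{unif} follows by letting $\e\to0$.

Let $\BB(X):=\big((1-5\alpha)/s_0,\ \alpha/s_1,\ 4\alpha/s_2\big)$. Let $\phi$ be a smooth function of $(s_0^2,s_1^2,s_2^2)$ with $\nabla\phi\ne0$, and $\nu=\nabla\phi/|\nabla\phi|$. Then $\frac1n\dv_{\R^n}\nu$ converges locally uniformly to
\begin{equation}\label{H}
\HH\phi:=\BB\cdot\nu=e^{-\xi}\,\frac{\phi_\xi-b\cdot\nabla_y\phi}{\sqrt{\phi_\xi^2+|\nabla_y\phi|^2/\alpha-(y\cdot\nabla_y\phi)^2}} .
\end{equation}
Define the monotone closed sets and the averages
\[
E_j:=\overline{\{v\ge t_j-\delta T_j\}}\ \subset\ E_j^+:=\overline{\{v>t_{j-1}\}},\qquad h_{i,j}:=\frac{T_ih_i+\dots+T_jh_j}{T_i+\dots+T_j},
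\]
with $E_0:=\overline\Omega$ and $h_{i,i-1}:=0$. Each of these sets is the closure of its interior, and $h_{i,j}$ increases in both indices.

\begin{lemma}\label{rules}
The following rules hold. In \textup{(R2)} and \textup{(R3)}, $X$ lies in the open octant.
\begin{itemize}
\item[(R1)] Let $j\ge i-1$. If $\nabla\phi(X)$ is a normal to $E_i^+$ at $X\ne0$ and $v\le t_{j+1}-2\delta T_{j+1}$ near $X$, then $\HH\phi(X)\le(1+C\alpha^2)h_{i,j}$.
\item[(R2)] Let $X\in(\inn E_{i-1})\cap O_i\cap\dots\cap O_j$ and $X\notin\inn E_j$. Then $|\BB(X)|\ge(1-C\alpha^2)h_{i,j}$. If $-\nabla\phi(X)$ is a normal to the complement of $\inn E_j$, then also $\HH\phi(X)\ge(1-C\alpha^2)h_{i,j}$. If $X\notin\inn E_j$ lies in $\Omega$ and in $O_{j'}$ for all $j'\le j$, the same holds with $\sqrt\alpha\lambda_jh_j$ in place of $h_{i,j}$.
\item[(R3)] If $X\notin E_j$ and $|\BB(X)|<h_j/(2\delta)$, then $v\le t_j-2\delta T_j$ near $X$.
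\end{itemize}
\end{lemma}

\begin{proof}
(R1). Let $t=t_{i-1}$ and $H=h_{i,j}/(1-3\delta)$. Then $\bar F(t')-\bar F(t)\le H(t'-t)$ for $t\le t'\le t_{j+1}-2\delta T_{j+1}$. Suppose that $\HH\phi(X)>H+2\e$. Make the maximum strict and add a constant to $\phi$. We obtain a neighborhood $\mathcal U$ of $X$ such that $\phi(X)>0$, $\phi<0$ on $E_i^+\cap\partial\mathcal U$, and $\dv\nu\ge n(H+\e)$ in $\mathcal U$.

By \eqref{unif}, there are $t^n\downarrow t$ with $u_n\le t^n$ near $\partial\mathcal U\cap\{\phi\ge0\}$. Let
\[
M:=(p-1)^{-1/2},\qquad\psi:=t^n+M\phi_-,\qquad\zeta:=(u_n-\psi)_+ .
\]
For $n$ large, $\zeta$ vanishes near $\partial\mathcal U$, and $u_n-\zeta1_{\mathcal U}$ is a competitor. We have
\[
\tfrac1p|\nabla u_n|^p\ge|\nabla u_n|-(p-1),\quad \tfrac1p|\nabla\psi|^p\le|\nabla\psi|+(p-1)^{1/3},\quad |\nabla u_n|-|\nabla\psi|\ge-\nu\cdot\nabla\zeta .
\]
Moreover, $\{\zeta>0,\ \phi\le0\}$ lies in a layer of width $C/M$. Hence minimality gives, with respect to the measure $\prod s_i^{d_i-1}dX$,
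\[
\int_{\mathcal U}\zeta\dv\nu\le n(H+o(1))\int_{\mathcal U\cap\{\phi>0\}}\zeta+C^n(p-1)^{1/3}.
\]
By monotonicity, $\zeta\ge c>0$ on a fixed ball contained in $\{\phi>0\}$ and in the open octant. Thus $c^n\le C^ne^{-n^2/3}$, which is false for $n$ large.

(R2). Now let $t=t_j-\delta T_j$ and $H=(1-C\alpha^2)h_{i,j}$. The convexity of $\chi$ and the bound $\delta T_{j'-1}\le\alpha^2T_{j'}$ give $\bar F(t)-\bar F(t')\ge H(t-t')$ for $t_{i-1}-\delta T_{i-1}\le t'\le t$. In the last case of (R2), and if $i=1$, the corresponding inequality holds for $0\le t'\le t$. The obstacle is at least $t$ near $X$. We repeat the argument above with the competitor $u_n\vee(t^n-M\phi_+)$, where $t^n\uparrow t$, and get the bound for $\HH\phi$.

For the bound on $|\BB|$, use the competitor $u_n\vee\big(t-M(|\cdot-X|-\rho)_+\big)$ and the field $\nu=(\cdot-X)/\max\{\rho,|\cdot-X|\}$. It satisfies $|\nu|\le1$ and $\dv\nu\le n(|\BB|+o(1))$. Then let $\rho\to0$.

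(R3). Suppose that $v(X')>t_j-2\delta T_j$ for some $X'$ near $X$. By monotonicity the same holds in an open set with $X'$ in its closure, and there the obstacle is at least $t_j$. The slopes of $\bar F$ between $t_j-\delta T_j$ and smaller levels above $t_j-2\delta T_j$ are at least $(1-\delta)h_j/\delta$. The last argument shows that, near $X'$, this open set lies in $E_j$. So $X'\in E_j$, which is impossible if $X'$ is close to $X$.
\end{proof}

\begin{lemma}\label{far}
We have $E_j^+\subset\overline{O_j}$. Moreover, $E_j^+\cap\partial C_j\subset\{y\le(3,3)\}$.
\end{lemma}

\begin{proof}
Outside $\overline{O_j}$, rule (R1) gives $\HH\phi\le0$. So $E_j^+$ is invariant there under the flow of $\BB$, which after a change of time is $\dot\xi=1$, $\dot y=-b(y)$. This flow preserves the complement of $\overline{O_j}$, because $b\cdot\nabla\Psi_j\ge0$ and $a_i-\eta_0>m_i$. Since $E_j^+$ is bounded, the first claim follows.

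At a point of $E_j^+\cap\partial C_j$, only films with $\Lambda_{j'}\ge\Lambda_j-C\lambda_*^2$ can be present, by Lemma~\ref{profile}(e). Apply (R1) to mollifications of $\xi-\alpha\Psi_j$. We get a vector $P$, each of whose components lies between the one-sided derivatives of $\Psi_j$, such that
\[
\log(1+\alpha b\cdot P)-\tfrac12\log\big(1+\alpha|P|^2-\alpha^2(y\cdot P)^2\big)-\alpha\Psi_j\le C\alpha\lambda_*^2,
\]
with $C$ independent of $\lambda_*$. Recall that $P_i=0$ where $y_i<m_i$. With $S=\alpha|y|^2\le1$, the left-hand side equals
\[
\log(1+\tfrac S2)-\tfrac12\log\big(1+\tfrac14S(1-S)\big)-\tfrac S4+O(\alpha(1+|y|))\ \ge\ \tfrac18\alpha|y|^2-C\alpha(1+|y|).
\]
So $|y|$ is bounded by an absolute constant. The left-hand side is then
\[
\alpha\Big(U(y\vee m)+\tfrac18\sum_i(y_i-3)_+^2+O(\lambda_*^2)\Big).
\]
For $\lambda_*$ small this excludes $\max_iy_i\ge3$.
\end{proof}

\section{Proof of the main results}\label{s:proof}

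We now let $\alpha\to0$, taking subsequences when needed. Monotone sets converge, together with their complements, in the local Hausdorff sense. By Lemma~\ref{obs}, the numbers $\gamma_j$ and $z_j$ are now given exactly by the functionals $I_{j,i}(v)$. For $j<k$, property (G1) and rule (R3) show that $E_j$ meets the region defining $I_{j,0}$. By monotonicity,
\begin{equation}\label{seed}
(\xi,y)=\big(\xi_j-2\alpha,(5,5)\big)\in\inn E_j\qquad\text{for every } j<k .
\end{equation}

Let $y$ stay in a compact subset of $(0,\infty)^2$ and $\xi\ge\xi_i-\alpha L$, with $1\le L\le C/\alpha$. Since $h_{i,j}\ge h_i$, the inequality in (R2) gives
\[
\phi_\xi+C|\nabla_y\phi|\ge e^{-2\alpha L}\big(\phi_\xi^2+|\nabla_y\phi|^2/(2\alpha)\big)^{1/2},
\]
and hence $|\nabla_y\phi|\le C\alpha\sqrt L\,\phi_\xi$. Applying Theorem~\ref{viab} to the complement of $\inn E_j$, we obtain the following \emph{spreading property}.
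\begin{itemize}
\item[(S)] In this region, let a curve run in $(\inn E_{i-1})\cap O_i\cap\dots\cap O_j$, with $\xi$ decreasing and $|dy/d\xi|\le1/(C\alpha\sqrt L)$. If it starts in $\inn E_j$, it stays in $\inn E_j$.
\end{itemize}

\subsection{The wall}
We first use the variables $(\xi,y)\in\R\times(0,\infty)^2$. Recall that $\xi_k=0$. Let $\tau_1\in[0,\infty]$ and $\tau_*\in[-\infty,\infty]$ be the limits of the rescaled $\xi_1$ and $\xi_*$. Let $W$ be the limit of $E_{i(k)}^+$. For rational $\tau\in(0,\tau_1)$, let $E^\tau$ be the limit of $E_j$, where $j$ is the last index with $\xi_j\ge\tau$. Write $D^\circ:=D\cap\{y>m\}$.

\begin{lemma}\label{wall}
We have $W\cap\{\xi=0\}\subset\{y\in\overline D\}$ and $[0,\tau)\times D^\circ\subset\inn E^\tau$. If $\tau_*\ge0$, then $(z_k,\lambda_k)\to(a,\lambda_*)$.
\end{lemma}

\begin{proof}
Since $v=0$ outside $\Omega$, we have $y\in\overline D$ on $W\cap\{\xi>\tau_*\}$. If $\tau_*=-\infty$, then $\lambda_j\to\infty$ by \eqref{early}. The last part of (R2) then allows arbitrary speeds inside $D$, and the lemma follows from \eqref{seed}. So assume $\tau_*>-\infty$, which gives $\tau_1=\infty$.

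\emph{Step 1: trajectories.} By \eqref{lam}, the values $\lambda_j$, placed at $\xi_j$, converge to a locally Lipschitz function $\lambda(\xi)$. Let $\tau<\tau'$. The slices of $\inn E^{\tau'}$ at fixed $\xi<\tau$ are connected and meet $\inn E^\tau$, by monotonicity and \eqref{seed}. Thus (S) shows that $E^\tau=E^{\tau'}$ in $\{\xi<\tau\}$. The set $E:=\bigcup_\tau E^\tau$ is closed and monotone, and $E\subset W\cap\{y\in\overline{D'}\}$.

A \emph{trajectory} is a curve with
\[
-\frac{dy}{d\xi}=b(y)+\lambda(\xi)\zeta(\xi),\qquad|\zeta|\le1 .
\]
We say \emph{inward} for decreasing $\xi$ and \emph{outward} for increasing $\xi$. We claim:
\begin{itemize}
\item[(W1)] An inward trajectory starting in $E$ stays in $E$, as long as $\xi\ge0$, $y\in D'$, and also $y\in D$ if $\xi\ge\tau_*$.
\item[(W2)] From each point of $W$ starts an outward trajectory contained in $W$. If $\tau_*=\infty$, it can be chosen with $\zeta=0$ outside $E$.
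\end{itemize}
Indeed, the last part of (R2) and \eqref{H} give $\phi_\xi-b\cdot\nabla_y\phi\ge\lambda(\tau)e^{\xi-\tau}|\nabla_y\phi|$ for $E^\tau$. Letting $\tau\downarrow\xi$, we obtain (W1) from Theorem~\ref{viab} and the continuous dependence of trajectories. In the same way, (R1) gives $\phi_\xi-b\cdot\nabla_y\phi\le\lambda(\xi)|\nabla_y\phi|$ for normals to $W$. Here we use that $t_{i(k)-1}\to0$ and that the obstacle excludes the films with $\xi_j<\xi-\e$. If $\tau_*=\infty$, then $\lambda$ is bounded. Outside $E$, rule (R3) then replaces $\lambda(\xi)$ by $Ce^{\xi-\tau}$ for every $\tau$, hence by $0$. This proves (W2).

By (R3), the functionals $I_{j,1}$ and $I_{j,2}$ measure, in the limit, the fraction of their regions occupied by $E$. Our goal is to show that, for $\xi\ge0$,
\begin{equation}\label{rect}
\{y\ge m\}\cap Z(\xi)\ \subset\ E(\xi)\ \subset\ W(\xi)\ \subset\ Z(\xi):=\{y_1\ge z_1(\xi)\}\cup\{y_2\ge z_2(\xi)\}.
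\end{equation}
Here $E(\xi)$ and $W(\xi)$ denote slices, $z=a$ for $\xi\ge\tau_*$, and $z$ solves the first two equations of \eqref{ode} for $\xi<\tau_*$.

\emph{Step 2: $\tau_*$ finite.} By \eqref{early}, $\lambda>\lambda_*$ for $\xi>\tau_*$, and $\lambda\to\infty$ as $\xi\to\infty$. Starting from \eqref{seed} at large $\xi$, an inward trajectory reaches $(a_1+\e,m_2)$ or $(m_1,a_2+\e)$, and can rest there while $\lambda\ge b_i(a_i+\e)$. By monotonicity and (W2), this gives \eqref{rect} for $\xi\ge\tau_*$. For $\xi<\tau_*$, (W1), (W2), and comparison for scalar ODEs give \eqref{rect} as long as $|z-a|<\eta_0$. By (G2) this remains true down to $\xi=0$.

\emph{Step 3: $\tau_*=\infty$.} By Lemma~\ref{far}, $y\in\overline{D'}$ on $W\cap\{\xi>1\}$. An outward trajectory with $\zeta\equiv0$ tends to $m\notin\overline{D'}$. So the trajectory in (W2) meets $E$. Going back from the first meeting point with $\zeta=0$, property (W1) shows that $W=E$ in $\{\xi\ge0\}$.

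We have $|\lambda-\lambda_*|\le\eta$ for $\xi\ge0$. If $\eta_0$ is small, every outward trajectory in $\overline{D'}$ eventually remains in a prescribed small neighborhood of $(a_1,m_2)$, or of $(m_1,a_2)$. To see this, consider limits as $\eta_0\to0$ of far translates. They are entire trajectories with $\lambda\equiv\lambda_*$, lying in a compact subset of $\overline D\cap\{0<y\le a\}$. The inequality $y_i<a_i$ is preserved outward, so one coordinate is identically $a_i$. This forces $\zeta=-e_i$, and then the other coordinate is at its rest point.

Consider an outward trajectory in $E$ of the first type, which lies near $(a_1,m_2)$ for $\xi\ge\xi'$. We claim that
\begin{equation}\label{flat}
(y_1(\xi),m_2)\in E(\xi)\qquad\text{if }\xi\ge0\text{ and }y_1>a_1-\eta_0\text{ on }[\xi,\infty).
\end{equation}
Since $b_1'(a_1)<2=b_2'(m_2)$, we have $b_1'\le\mu_1<\mu_2\le b_2'$ in our neighborhood. On $[\xi'+T,\xi'+T+1]$, where the mean of $\zeta_2$ is small, replace $\zeta$ by $(1-\e)\zeta-\e e_2$, with $\e=Ke^{-\mu_2T}$. Going inward, this lowers $y_2$ by at least $c\e$, and the difference then grows at rate at least $\mu_2$. For $K$ large, the new trajectory therefore satisfies $y_2\le m_2$ at some $\xi\ge\xi'$. There we may raise $y_2$ to $m_2$, by monotonicity, and continue with the control $(\zeta_1,0)$. The change in $y_1(\xi)$ is $O(\e e^{\mu_1T})$, which tends to $0$ as $T\to\infty$. So (W1) gives \eqref{flat}.

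Let $z_1(\xi):=\min\{y_1:(y_1,m_2)\in E(\xi)\}$, and define $z_2$ symmetrically. Monotonicity and (G2) give $z_i\ge a_i-\eta$ for $\xi>0$. Thus the condition in \eqref{flat} never fails, and $y_1\ge z_1$ along trajectories of the first type. Likewise, $y_2\ge z_2$ along those of the second type. This proves the inclusions in \eqref{rect}, and (G2) shows that $z_i$ is finite. The outward trajectory from $(z_1,m_2)$ must be of the first type. Using it, and the inward trajectory with $\zeta=-e_1$, we see that $z_1$ solves its equation in \eqref{ode}. The same holds for $z_2$.

\emph{Step 4: feedback.} By \eqref{rect}, the measurements $z_j$ converge to $z(\xi)$, locally uniformly in $\xi\ge0$. Hence, by \eqref{lam}, $(z,\lambda)$ solves \eqref{ode} with $\omega=\omega(z,\lambda)$ for $0<\xi<\tau_*$. If $\tau_*$ is finite, this solution starts at the equilibrium. If $\tau_*=\infty$, it has been within distance $\eta$ of an asymptotically stable equilibrium for all past times. In both cases $(z,\lambda)\equiv(a,\lambda_*)$ there. The lemma now follows from \eqref{rect} and monotonicity.
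\end{proof}

\subsection{The caps}\label{ss:caps}
We now use the variables $(y,w)$ and the indices at bounded distance from $k$. The set $E_j$ converges to $\{w\le g_j(y)\}$, where $g_j$ is upper semicontinuous and $g_j+\Gamma$ is nondecreasing in each variable. By Lemma~\ref{wall}, $g_j=-\infty$ outside $\overline D$. On $\overline D$,
\begin{equation}\label{gbar}
g_{j+1}\le g_j\le\bar g_j:=\Lambda_j+\Psi_j-\Gamma+\eta\le\Lambda_j+G_j\circ\sigma_j+\eta .
\end{equation}
If the index $1$ is present, the domain gives $g_1\le g_0:=\bar g_1-\eta$. For $\phi=w-\varphi(y)$, formula \eqref{H} and the definition of $\BB$ give
\begin{equation}\label{expand}
\log\HH\phi=\alpha\big(U-w-\tfrac12|\nabla\varphi|^2\big)+O(\alpha^2),\qquad\log|\BB|=\alpha(U-w)+O(\alpha^2).
\end{equation}

The set $E_j^+$ has the same limit as $E_j$. Otherwise we could touch its limit from above by a steep paraboloid at a point with $w>g_j(y)$, and (R3) and (R1) would give $\HH\phi\le0$. By (R3) and Laplace's method,
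\begin{equation}\label{gamma}
\gamma_j=\max\Big\{-2\eta,\ \max_Qg_j-\Lambda_j-G_j(0)\Big\}.
\end{equation}
Let $M_j:=\max g_{j+1}-\Lambda_j$. Let $\kappa(c):=0$ for $c>M_j$ and $\kappa(c):=\frac23\Delta_j$ for $c\le M_j$. We need four properties.

\begin{itemize}
\item[(F1)] Let $\min G_j-4\eta<c\le g_j(y)-\Lambda_j$. Then from $(y,c)$ starts a Lipschitz \emph{ascending path}, along which
\[
c\le g_j(y)-\Lambda_j\qquad\text{and}\qquad\dot c\ge\tfrac12|\dot y|^2+U(y)-c-\kappa(c).
\]
It is defined as long as $c>\min G_j-4\eta$. At a maximum point of $g_j$ where $g_j>\max g_{j+1}$, we have $g_j\ge\Lambda_j+U$.
\item[(F2)] For $j<k$, the function $g_j$ is Lipschitz on $\Sigma:=\overline D\cap\{m\le y\le(6,6)\}$, with a constant independent of $\eta$. The function $g_k$ is Lipschitz on $\Sigma$ if it is finite at some interior point.
\item[(F3)] In these cases $\frac12|\nabla g_j|^2+g_j-U\le\Lambda_j$ a.e. in $\Sigma\cap\{g_j<g_{j-1}\wedge\bar g_j\}$. For $j=1$ this holds a.e. in $\Sigma\cap\{\sigma_1>-\ell,\ y<(3,3)\}$.
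\item[(F4)] If $y\in\inn\Sigma$ and $\Lambda_k+U(y)<w<(g_{k-1}\wedge\bar g_k)(y)$, then $g_k(y)\ge w$.
\end{itemize}

To prove (F1), note that $\max g_{j+2}<\Lambda_j+\min G_j-4\eta$ by Lemma~\ref{profile}(c), and that $T_{j+1}/(T_j+T_{j+1})\le3/5$. Suppose that $\varphi$ touches $g_j$ from above at height $\Lambda_j+c$. Then (R1), (R3), and \eqref{expand} give $\frac12|\nabla\varphi|^2\ge q:=U-c-\kappa(c)$. This contains the last assertion of (F1). The velocity with $\dot y$ of length $\sqrt{2q_+}$ in the direction of $\nabla\varphi$, and $\dot c=\frac12|\dot y|^2+q$, satisfies $\dot c\le\nabla\varphi\cdot\dot y$. For normals with no $w$ component we take $\dot y=0$. Theorem~\ref{viab} now applies, since the relevant part of $\{w\le g_j\}$ is bounded and stays away from $\{y_1y_2=0\}$.

To prove (F2), let $K:=(\Sigma+(\e,\e))\cap\Sigma$, and let $L_0$ be a large constant. Fix $j$ with $\Lambda_j\ge2L_0$ and put $\xi':=\xi_j-2\alpha L_0$. Let $j(L)$ be the last index with $\xi_{j(L)}\ge\xi'+2\alpha L$. Before passing to the limit in $\alpha$, consider the statement
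\[
P(L):\qquad[\xi',\xi'+\tfrac32\alpha L]\times K\subset\inn E_{j(L)} .
\]
For $L_0\le L\le1/\alpha$, $P(L)$ implies $P(L/2)$. Indeed, by \eqref{seed} and (S), the set $\inn E_{j(L/2)}$ contains $[\xi',\xi'+\alpha(L-C\sqrt L)]\times K$. If $\tau_1>0$, Lemma~\ref{wall} gives $P(\tau/(2\alpha))$ for small $\tau$. If $\tau_1=0$, property (S) for $E_1$ inside $\Omega$ gives $P((\xi_1-\xi')/(2\alpha))$. Iterating, we reach some $L\le L_0$. So in the limit $g_j\ge\Lambda_j-C$ on $\inn\Sigma$, with $C$ independent of $\e$ and $\eta$.

Consequently, for each $j\le k$ there is $i\le j$, with $j-i\le C$, such that $i=1$ or $g_{i-1}>\bar g_j$ on $\inn\Sigma$. The obstacles are Lipschitz. Thus (S) gives a Lipschitz bound for $g_j$ in $\inn\Sigma$, in terms of a lower bound for $g_j-\Lambda_j$ at one point. For $j<k$ this lower bound is \eqref{seed}. By monotonicity and upper semicontinuity, $g_j$ equals its continuous extension on $\partial\Sigma$. This proves (F2).

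Properties (F3) and (F4) are the limits of (R2), by \eqref{expand}. For $j=1$ we also use that $g_0$ itself satisfies the inequality in (F3) on the set indicated.

\begin{lemma}\label{upper}
For all $j$ we have $g_j\le\Lambda_j+G_j\circ\sigma_j$ on $\overline D$, and $M_j\le G_j^{\gamma_j}(\ell)\le G_j(\ell)$.
\end{lemma}

\begin{proof}
We omit the index $j$ from $G$, $V$, $\sigma$, $\gamma$, and $M$. Let $B$ be a Lipschitz, piecewise $C^1$ function. Along an ascending path, the excess $\mathsf e:=c-B(\sigma)$ satisfies
\begin{equation}\label{excess}
\dot{\mathsf e}+\mathsf e\ge\tfrac12\big(|\dot y|^2-\dot\sigma^2\big)+\tfrac12(\dot\sigma-B')^2+(U-V)+\Big[V-B-\kappa-\tfrac12(B')^2\Big].
\end{equation}
By \eqref{gbar} and Lemma~\ref{profile}(a), there is $c_0>0$ such that
\begin{equation}\label{rise}
\dot c\ge c_0\qquad\text{if }\sigma\ge\ell-c_0,\ \text{ or if }\sigma\ge0\text{ and }\kappa=0 .
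\end{equation}

Suppose that $M>G^\gamma(\ell)$. Let $y^*$ be a maximum point of $g_{j+1}$, and $\sigma^*=\sigma(y^*)$. By \eqref{top} and \eqref{gbar} for $j+1$, we have $\sigma^*\ge\ell-o(1)$ as $\eta\to0$. By (F1) for $j+1$ and \eqref{rule},
\[
M\ge G^\gamma(\ell)-V(\ell)+V(\sigma^*).
\]
The function $G^\gamma-V$ is strictly increasing near $\ell$, by Lemma~\ref{profile}(b). Therefore $M>B(\sigma^*)$, where $B(\sigma):=G^\gamma(\sigma\wedge\ell)$.

Follow an ascending path for $g_j$ from $(y^*,M)$. While $\sigma\ge0$, \eqref{rise} gives $\kappa=0$ at positive times and $\dot c\ge c_0$. Also $\mathsf e$ stays positive, by \eqref{excess} where $\sigma<\ell$, and because $\dot{\mathsf e}=\dot c$ elsewhere. But $\mathsf e\le0$ on $\{\sigma=0\}$, by \eqref{gamma}. So $\sigma$ stays positive and $c\to\infty$, a contradiction. Hence $M_j\le G_j^{\gamma_j}(\ell)$ for every $j$. By \eqref{top}, and by $g_1\le g_0$ for $j=1$, this means that $g_j\le\Lambda_j+\max G_j$ for every $j$.

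Now take $B=G$. We show that no ascending path can have $\mathsf e(0)>0$ if the bracket in \eqref{excess} is nonnegative whenever $\mathsf e>0$. Along such a path $\mathsf e$ stays positive, so $\sigma>-\ell$. Where $\sigma<0$, Lemma~\ref{profile}(a),(b) gives
\[
\dot c\ge V(\sigma)-V(-\ell)\ge c_1(\max G-G(\sigma))^{2/3}>c_1(\max G-c)^{2/3}.
\]
Together with \eqref{rise}, this forces $c$ to exceed $\max G$ in finite time, which is impossible.

We apply this twice. If $c(0)>M$, then $\kappa=0$ along the path and the bracket is nonnegative. Hence $g_j-\Lambda_j\le(G\circ\sigma)\vee M$, and so $\gamma\le0$ and $M\le G(\ell)$. Now let $\mathsf e(0)>0$ be arbitrary. If $\mathsf e>0$ and $\kappa\ne0$, then $G(\sigma)<G(\ell)$, so $\sigma>\ell$ and the bracket is again nonnegative. Thus $g_j-\Lambda_j\le G\circ\sigma$.
\end{proof}

\begin{lemma}\label{lower}
In the limit, $\gamma_k=0$.
\end{lemma}

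\begin{proof}
\emph{Step 1: the previous caps are almost exact.} Let $j<k$. Follow an ascending path, with parameter $\vartheta\ge0$, from a maximum point of $g_j$ on $Q$, and take $B=G_j$ in \eqref{excess}. By (G1), \eqref{gamma}, and Lemma~\ref{upper}, we have $\mathsf e(0)\ge-\eta$ and $\mathsf e\le0$. Until $\sigma_j$ reaches $-\ell$, the height $c$ is nondecreasing, $\kappa=0$, and the bracket vanishes. So $|\mathsf e|\le\eta$, and the first three terms on the right of \eqref{excess} have integral at most $\eta$.

Hence, as $\eta\to0$, the path approaches the path on $\partial D$ that starts at $a$ and solves $\dot\sigma=G_j'(\sigma)$. The latter covers the arc $\{-\ell<\sigma_j\le0\}$ of $\partial D$ in finite time. By (F2), $g_j\ge\Lambda_j+G_j(0)-o(1)$ on this arc. Since $M_j\le G_j(\ell)$, we get $g_{j+1}<g_j$ in a neighborhood of the closed arc, independent of $\eta$.

If $k\ge2$, it follows that the inequality in (F3) holds for $g_{k-1}$ in a fixed neighborhood of the arc $\{0\le\sigma_{k-1}\le\ell\}$. For $k=2$ this is the last part of (F3). Write $g:=g_{k-1}-\Lambda_{k-1}$. By approximation from the interior,
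\begin{equation}\label{along}
\frac d{d\vartheta}\big(e^\vartheta g(\tilde y)\big)\le e^\vartheta\big(\tfrac12|\dot{\tilde y}|^2+U(\tilde y)\big)
\end{equation}
along every Lipschitz curve $\tilde y$ in $\overline D$ that lies in this neighborhood.

\emph{Step 2: for $k\ge2$, the maximum of $g$ on $Q$ is attained at $a$.} Consider the ascending path of Step 1 for $j=k-1$, on a short interval $[0,\vartheta_0]$ independent of $\eta$. It satisfies
\begin{equation}\label{calib}
\frac d{d\vartheta}\big(e^\vartheta c\big)\ge e^\vartheta\big(\tfrac12|\dot y|^2+U(y)\big),\qquad c\le g(y),\qquad c(0)=g(y(0)).
\end{equation}
By \eqref{along} and \eqref{calib}, it minimizes $\int e^\vartheta(\frac12|\dot y|^2+U)$ among nearby curves in $\overline D$ with the same endpoints. If it did not meet $\partial D$, it would solve $\ddot y+\dot y=\nabla U(y)$. This is impossible for $\eta$ small, because one coordinate $y_i$ tends uniformly to $a_i$, where $\partial_iU>0$.

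So $y(\vartheta_1)\in\partial D$ for some $\vartheta_1\le\vartheta_0$. The curve $\tilde y=y\wedge a$ runs in $\partial D$ from $a$ to $y(\vartheta_1)$, with $|\dot{\tilde y}|\le|\dot y|$ and $U(\tilde y)\le U(y)$. Comparing \eqref{along} and \eqref{calib} on $[0,\vartheta_1]$ gives $g(a)\ge c(0)$. That is, $g(a)=G_{k-1}(0)+\gamma_{k-1}$.

\emph{Step 3: the new film is trapped.} Let $k\ge2$ and $\gamma=\gamma_{k-1}$. Along $\partial D$, \eqref{along} gives $g'\ge-\sqrt{2(V_{k-1}-g)}$. Hence $g\ge G_{k-1}^\gamma$ for $\sigma_{k-1}$ in an interval slightly larger than $[0,\ell]$. For $\sigma_{k-1}$ slightly larger than $\ell$, Lemma~\ref{profile}(b) and \eqref{rule} show that on $\partial D$
\[
\Lambda_k+U<\Lambda_{k-1}+G_{k-1}^\gamma\le g_{k-1}\wedge\bar g_k .
\]
We apply (F4) at nearby interior points and let $\sigma_{k-1}\downarrow\ell$. By \eqref{top}, $g_k=\Lambda_k+\max G_k$ at the point of $\partial D$ where $\sigma_k=-\ell$. For $k=1$ this follows directly from (F4), since $\Lambda_1+U<g_0$ on $\partial D$ for $\sigma_1$ slightly smaller than $-\ell$.

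The inequality in (F3) holds for $g_k$ near the arc $\{-\ell<\sigma_k\le0\}$. Indeed, for $k\ge2$ we have there $g_k<\Lambda_k+\max G_k\le g_{k-1}$. On this arc, $\rho:=\Lambda_k+G_k-g_k\ge0$ therefore satisfies
\[
\rho'\le\frac{\rho}{\sqrt{2(V_k-G_k)}},\qquad\rho(-\ell)=0 .
\]
The coefficient is $O((\sigma+\ell)^{-1/2})$, hence integrable, and so $\rho\equiv0$. By \eqref{gamma}, $\gamma_k=0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{key}]
We show that the index $k$ of Section~\ref{s:lim} is good for $\alpha$ small and $n$ large. Properties (G1) and (G2) follow from Lemmas~\ref{lower} and~\ref{wall}.

For (G3), suppose that $E_k^+$ meets $\partial C_k$ along our sequence $\alpha\to0$. By Lemma~\ref{far}, $y\le(3,3)$ at the contact point. By monotonicity we may replace $y$ by $y\vee m$, which does not change $\Psi_k$. In the limit, $g_k=\Lambda_k+G_k\circ\sigma_k+\eta$ at some point, contradicting Lemma~\ref{upper}. So $E_k^+\subset C_k$, and \eqref{unif} gives (G3).

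Property (G4) is trivial for $k=1$. For $k\geq2$, Lemma~\ref{wall} shows that the point $\xi=-\e$, $y=a-\frac12(\eta_0,\eta_0)$ is not in $W$ if $\e$ is small. By monotonicity, $E_{i(k)}^+$ is disjoint from $\{\xi\ge0,\ y\notin D'\}$ for $\alpha$ small. Then \eqref{unif} gives (G4).

This contradiction shows that, for some $\alpha$ and all large $n$, every index is good. We return to the original scale. Let $x\neq0$, and let $j$ be the first index with $x\notin O_j$. Then $\bar u\ge t_{j-1}+\delta T_j$ near $x$. If $x\notin C_j$, we apply (G3). Otherwise $y\notin D'$ and $\xi\ge\xi_j-1/\alpha$. Choosing $k$ with $\xi_k\le\xi\le\xi_{k-1}$, we have $j\ge i(k)$, and we apply (G4). In both cases $u\le t_{j-1}+\delta T_j/2$ near $x$. This proves (a).

By (G1) and Lemma~\ref{obs}, $I_{k,0}(u)$ is bounded below uniformly in $k$. So $u\ge t_{k-1}$ on a fixed fraction of $B_{2/h_k}$. Since $t_k\ge h_k^\beta$ and $h_{k+1}\le2h_k$, statement (b) follows.
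\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\Omega$, $F$, and $u$ from Proposition~\ref{key}. The constraint $v\ge0$ is inactive, because $\E(v_+)\le\E(v)$. By (a), $u$ minimizes $\E$ under all perturbations in $W_0^{1,p}(\Omega)$ that vanish in a fixed neighborhood of $0$ and are small in $L^\infty$. So $u$ solves \eqref{eq} in $\Omega\setminus\{0\}$. It solves it in $\Omega$ as well, since $f(u)\in L^1$ and $p<n$. It is positive, and belongs to $C^1(\overline\Omega\setminus\{0\})$ by \cite{DiB,L,T}. The weak Harnack inequality \cite{Tr} and (b) give $u\ge c|x|^{-\beta}$ near $0$.

The set $\{\nabla u=0\}$ has measure zero, because a locally bounded right-hand side vanishes a.e. on the critical set \cite{Lou}, while $f>0$. For $P\neq0$ and $p<2$, the concavity of $s\mapsto s^{p/2}$ gives
\[
0\le\frac{|P+\e P'|^p+|P-\e P'|^p-2|P|^p}{p\,\e^2}\le|P|^{p-2}|P'|^2 .
\]
Let $\varphi$ be a bounded admissible test function vanishing near $0$. Divide the inequality $\E(u+\e\varphi)+\E(u-\e\varphi)-2\E(u)\ge0$ by $\e^2$. Dominated convergence gives \eqref{stab}. The general case follows by truncation. This proves (i).

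Next, let $\zeta_K\uparrow1$ be smooth nonnegative functions with compact support, and put $f_K:=\zeta_Kf+(1-\zeta_K)(p-1)$. Let $u_K$ be the smallest minimizer for $f_K$ under the same obstacle. By Lemma~\ref{lattice}, $u_K\le u_{K+1}\le u$. Comparison with $0$ gives $\int|\nabla u_K|^p\le p\int_\Omega F(\bar u)$. By lower semicontinuity, $\lim u_K$ is a minimizer for $f$, and hence it equals $u$.

As above, $u_K$ solves \eqref{dir}. It is regular, because $f_K$ is bounded. Since $\bar u\to\infty$ at the origin, $\bar u-u_K$ has a positive lower bound in all of $\Omega$. So the previous argument proves \eqref{stab} for $u_K$ and all admissible $\varphi$. This proves (ii).

Finally, let $p_0:=1+e^{-n_0^2}$. For $p\le p_0$, we restrict $u_K$ to a ball centered at $0$ and rescale. This violates \eqref{apriori}, so $N(p)\le n_0$. For $p_0<p\le2$, the exponential nonlinearity \cite{GPP,JS} gives $N(p)<1+p+4p/(p-1)\le3+8e^{n_0^2}$. This proves \eqref{bounded}.
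\end{proof}

\appendix
\section{}\label{app}

Here we prove Lemma~\ref{profile}. Let $d:=\lambda_*/2$, so that $a_i-m_i=d+O(d^2)$. Let
\[
\varrho_0:=(7/27)^{1/3},\qquad\ell:=d(1-\varrho_0).
\]
We define $q=-G_k'$ by solving
\[
\dot\sigma=q,\qquad\dot q=q+V_k'(\sigma),
\]
starting from rest at $\sigma=-\ell$. When $\sigma$ reaches $\ell$ we divide $q$ by $\sqrt3$, and we stop at $\sigma=\ell_k$. As long as $q>0$, this is equivalent to the equations in (a).

Measure $\sigma$ and $q$ in units of $d$, and $V_k$, $G_k$, $\Delta_k$ in units of $d^2$. As $d\to0$, the function $V_k$ converges in $C^2$, on each side of $0$, to $1+\varrho^2$, where $\varrho=1-|\sigma|$. Along $\partial D$, the component $b_i$ corresponding to the varying coordinate converges to $2\varrho$. By continuous dependence, it is enough to check strict versions of the assertions in this limit.

\textbf{Case 1, $\boldsymbol{\sigma<0}$.} The quantity $(q+\varrho)(2\varrho-q)^2$ is conserved and equals $4\varrho_0^3=28/27$. Hence $0<q<2\varrho$ for $\varrho_0<\varrho\le1$, and $q=4/3$ at $\varrho=1$. The inequality $q<2\varrho$ gives (d) on this side. On the other side (d) is clear, since both terms increase with the varying coordinate.

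\textbf{Case 2, $\boldsymbol{\sigma>0}$.} Now $(q-\varrho)(q+2\varrho)^2$ is conserved, and equals $100/27$ up to $\sigma=\ell$. So $q>\varrho$. At $\sigma=\ell$, the ratio $\mu:=q/\varrho_0$ satisfies
\[
(\mu-1)(\mu+2)^2=100/7,\qquad\text{and therefore}\qquad\sqrt3<\mu<2 .
\]
The inequality $\mu<2$ gives (b). Moreover, $\Delta=\mu^2\varrho_0^2/2>\frac32\varrho_0^2$.

After the division by $\sqrt3$, the ratio $q/\varrho_0$ lies in $(1,2/\sqrt3)$. The conserved quantity is then positive and smaller than $2\varrho_0^3$. Thus $q$ stays positive up to $\varrho=0$, which completes (a), and its final value satisfies $q^2<2\varrho_0^2$. Consequently,
\[
\max G-\min G=\varrho_0^2+\tfrac23\Delta+\tfrac12q^2<2\varrho_0^2+\tfrac23\Delta<2\Delta .
\]
This is (c). Statement (e) follows from the scaling.

\begin{thebibliography}{99}

\bibitem{BS} Brock, F.; Solynin, A. Yu. An approach to symmetrization via polarization, {\it Trans. Amer. Math. Soc.}, 352 (2000), 1759--1796.

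\bibitem{C} Cabr\'e, X. Stable solutions to reaction-diffusion elliptic problems, {\it preprint}, arXiv:2603.03161 (2026).

\bibitem{CCaSa} Cabr\'e, X.; Capella, A.; Sanch\'on, M. Regularity of radial minimizers of reaction equations involving the $p$-Laplacian, {\it Calc. Var. Partial Differential Equations}, 34 (2009), 475--494.

\bibitem{CFRS} Cabr\'e, X.; Figalli, A.; Ros-Oton, X.; Serra, J. Stable solutions to semilinear elliptic equations are smooth up to dimension 9, {\it Acta Math.}, 224 (2020), 187--252.

\bibitem{CMS} Cabr\'e, X.; Miraglio, P.; Sanch\'on, M. Optimal regularity of stable solutions to nonlinear equations involving the $p$-Laplacian, {\it Adv. Calc. Var.}, 15 (2022), 749--785.

\bibitem{CasSa} Castorina, D.; Sanch\'on, M. Regularity of stable solutions of $p$-Laplace equations through geometric Sobolev type inequalities, {\it J. Eur. Math. Soc.}, 17 (2015), 2949--2975.

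\bibitem{CLSW} Clarke, F. H.; Ledyaev, Yu. S.; Stern, R. J.; Wolenski, P. R. {\it Nonsmooth Analysis and Control Theory}, Springer (1998).

\bibitem{DiB} DiBenedetto, E. $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, {\it Nonlinear Anal.}, 7 (1983), 827--850.

\bibitem{ES} Evans, L. C.; Souganidis, P. E. A PDE approach to geometric optics for certain semilinear parabolic equations, {\it Indiana Univ. Math. J.}, 38 (1989), 141--172.

\bibitem{GPP} Garc\'ia Azorero, J.; Peral, I.; Puel, J.-P. Quasilinear problems with exponential growth in the reaction term, {\it Nonlinear Anal.}, 22 (1994), 481--498.

\bibitem{HZZ} Huang, L.-H.; Zhou, Y.; Zou, W. Interior regularity for stable solutions of semilinear elliptic equations with sign-changing nonlinearities, {\it preprint}, arXiv:2610.21641 (2026).

\bibitem{I} Ilmanen, T. Elliptic regularization and partial regularity for motion by mean curvature, {\it Mem. Amer. Math. Soc.}, 108 (1994), no. 520.

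\bibitem{JS} Jacobsen, J.; Schmitt, K. The Liouville--Bratu--Gelfand problem for radial operators, {\it J. Differential Equations}, 184 (2002), 283--298.

\bibitem{KS} Kohn, R. V.; Sternberg, P. Local minimisers and singular perturbations, {\it Proc. Roy. Soc. Edinburgh Sect. A}, 111 (1989), 69--84.

\bibitem{L} Lieberman, G. M. Boundary regularity for solutions of degenerate elliptic equations, {\it Nonlinear Anal.}, 12 (1988), 1203--1219.

\bibitem{Lou} Lou, H. On singular sets of local solutions to $p$-Laplace equations, {\it Chin. Ann. Math. Ser. B}, 29 (2008), 521--530.

\bibitem{Luo} Luo, W. Stable solutions to $p$-Laplacian type equations with variable coefficients, {\it preprint}, arXiv:2611.00730 (2026).

\bibitem{M} Miraglio, P. Boundedness of stable solutions to nonlinear equations involving the $p$-Laplacian, arXiv:1907.13027 (2019).

\bibitem{San} Sanch\'on, M. Boundedness of the extremal solution of some $p$-Laplacian problems, {\it Nonlinear Anal.}, 67 (2007), 281--294.

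\bibitem{So} Sontag, E. D. {\it Mathematical Control Theory}, 2nd ed., Springer (1998).

\bibitem{T} Tolksdorf, P. Regularity for a more general class of quasilinear elliptic equations, {\it J. Differential Equations}, 51 (1984), 126--150.

\bibitem{Tr} Trudinger, N. S. On Harnack type inequalities and their application to quasilinear elliptic equations, {\it Comm. Pure Appl. Math.}, 20 (1967), 721--747.

\end{thebibliography}
\end{document}
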